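\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=2.5cm]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\RT}{{\mathbb{R}^3}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\e}{\varepsilon}
\newcommand{\de}{\partial}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\diag}{diag}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\title[Sphalerons in broken gauge theories]{Existence of sphalerons in the electroweak theory and in general broken gauge theories}
\author{Claude}
\date{Autonomous unpublished manuscript}

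\begin{document}

\begin{abstract}
We consider the static Yang--Mills--Higgs equations in $\RT$ with a compact gauge group and a nondegenerate orbit of vacua. We prove that a nontrivial finite-energy solution exists as soon as the vacuum breaks a nonabelian generator. For the Weinberg--Salam model, with any mixing angle and any Higgs mass, we show that the height of the barrier between vacua is the total energy of finitely many solutions. We also obtain the axially symmetric sphaleron and a sequence of multisphalerons with diverging energies. The main tool is a functional with an additional dilation variable, which prevents the energy from leaking into the massless fields.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a compact connected matrix Lie group acting orthogonally on $\R^N$, and let its Lie algebra $\fg$ carry an invariant scalar product. For a $\fg$-valued $1$-form $A$ on $\RT$ and $\Phi\colon\RT\to\R^N$, consider the Yang--Mills--Higgs system
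\begin{equation}\label{YMH}
\sum_i D_iF_{ij}=\mathcal J_j,\qquad \sum_i D_iD_i\Phi=\nabla V(\Phi)\qquad\text{in }\RT.
\end{equation}
Here $D_i=\de_i+A_i$ is the covariant derivative, $F_{ij}=\de_iA_j-\de_jA_i+[A_i,A_j]$, and $\langle\mathcal J_j,\xi\rangle=\langle D_j\Phi,\xi\Phi\rangle$ for all $\xi\in\fg$. We assume that
\begin{enumerate}[label=(V\arabic*),ref=V\arabic*]
\item\label{V1} $V\in C^\infty(\R^N)$ is $G$-invariant and vanishes on an orbit $\M:=G\phi_0$;
\item\label{V2} $V(\phi)\ge c_0\dist(\phi,\M)^2$ for some $c_0>0$;
\item\label{V3} $|D^2V(\phi)|\le C(1+|\phi|^2)$;
\item\label{V4} $\xi\phi_0\ne0$ for some $\xi\in[\fg,\fg]$.
\end{enumerate}
Condition \eqref{V2} excludes massless scalar particles, and \eqref{V4} says that some nonabelian symmetry is spontaneously broken. The stabilizer of $\phi_0$ is arbitrary. Its generators correspond to massless gauge fields.

The main example is the bosonic sector of the \emph{Weinberg--Salam model}:
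\begin{equation}\label{WS}
G=U(2),\qquad \R^N=\mathbb C^2,\qquad V(\phi)=\frac\lambda4(|\phi|^2-1)^2,\qquad \phi_0=(0,1).
\end{equation}
The scalar product makes $-\frac{\mathrm i}2g\tau_a$ ($a=1,2,3$) and $-\frac{\mathrm i}2g'\,\mathrm{Id}$ orthonormal, where the $\tau_a$ are the Pauli matrices. The constants $\lambda,g,g'>0$ are arbitrary, and the mixing angle is given by $\tan\theta_W=g'/g$.

We briefly describe where the problem comes from. In \eqref{WS} the vacuum manifold is $\mathbb S^3$, so there are no monopoles. Manton \cite{M83} observed that vacua with different winding numbers are separated by an energy barrier, and argued that a static solution should sit on top of it. Klinkhamer and Manton \cite{KM} named it the \emph{sphaleron}. Its energy governs baryon number violation at high temperature \cite{KRS}. The same topological reasoning suggests solutions in a large class of gauge theories \cite{FH,M19}. It does not prove that they exist, because the Palais--Smale condition fails.

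\medskip

System \eqref{YMH} is the Euler--Lagrange system of $E=Y+K+P$, where, for $u=(A,\Phi)$,
\[
Y(u)=\frac12\int_\RT|F|^2\,dx,\qquad K(u)=\frac12\int_\RT|D\Phi|^2\,dx,\qquad P(u)=\int_\RT V(\Phi)\,dx
\]
and $|F|^2=\sum_{i<j}|F_{ij}|^2$. The energy is invariant under the gauge transformations
\[
U\cdot u=(UAU^{-1}-dU\,U^{-1},\,U\Phi),\qquad U\in H^2_\loc(\RT,G).
\]
We call a solution \emph{nontrivial} if $0<E(u)<+\infty$, and we set $X:=(0,\phi_0)+H^1(\RT)$.

Our first result concerns the general system.

\begin{theorem}\label{th:gen}
If \eqref{V1}--\eqref{V4} hold, then \eqref{YMH} has a smooth nontrivial solution. Moreover, the infimum of the energies of the nontrivial solutions is attained.
\end{theorem}

In the model \eqref{WS}, let $U_0\colon\RT\to SU(2)$ be smooth, equal to $\mathrm{Id}$ outside a compact set, and of degree one. The height of the barrier is
\[
c_{\rm ew}:=\inf\Big\{\max_{[0,1]}E\circ\gamma:\ \gamma\in C([0,1],X),\ \gamma(0)=(0,\phi_0),\ \gamma(1)=U_0\cdot(0,\phi_0)\Big\}.
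\]

\begin{theorem}\label{th:bar}
In the model \eqref{WS}, for all $\lambda,g,g'>0$, there are $m\ge1$ and smooth nontrivial solutions $u^1,\dots,u^m$ such that $c_{\rm ew}=E(u^1)+\dots+E(u^m)$.
\end{theorem}

To find solutions of a prescribed shape, let $R_\theta$ be the rotation by $\theta$ about the $x_3$-axis and let $\tau$ be the reflection $x_3\mapsto-x_3$. These maps generate a group $\Sigma\subset O(3)$. For $n\ge1$ define a homomorphism $\rho_n\colon\Sigma\to U(2)$ by
\[
\rho_n(R_\theta)=\diag(e^{\mathrm in\theta},1),\qquad\rho_n(\tau)=\diag(1,-1),
\]
and, writing $\sigma^*u=(\sigma^*A,\Phi\circ\sigma)$, set
\[
\cS_n:=\{u\text{ smooth}:\ E(u)<+\infty,\ \sigma^*u=\rho_n(\sigma)\cdot u\text{ for all }\sigma\in\Sigma\}.
\]

\begin{theorem}\label{th:multi}
In the model \eqref{WS}, for all $\lambda,g,g'>0$ and every $n\ge1$, the infimum of $E$ over $\cS_n$ is attained by a nontrivial solution $u_n$, whose Higgs field vanishes at the origin. Furthermore, $E(u_n)\to+\infty$ as $n\to+\infty$.
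\end{theorem}

The solution $u_1$ has the axial and reflection symmetries of the sphaleron computed numerically in \cite{KKB}. For $n\ge2$, $u_n$ has those of the multisphalerons of \cite{KK}.

When $\theta_W=0$ the $U(1)$ field decouples, the spherical ansatz of \cite{DHN} reduces \eqref{YMH} to ordinary differential equations, and existence was proved by Burzlaff \cite{Bu}. This reduction is lost when $\theta_W\ne0$. For that case, which is the physical one, we know only of perturbative and numerical evidence \cite{KM,KKB,KK}. The closest rigorous min--max results deal with $G=SU(2)$ in the adjoint representation. They are due to Taubes \cite{T82,T85} for $V=0$, and to Sibner and Talvacchia \cite{ST} and Cheng, Fadel and Lara \cite{CFL} for a quartic potential. In that model, and in others with spherically symmetric monopoles, the existence statement of Theorem \ref{th:gen} is not new. To our knowledge, it has not been proved for general groups and representations, and Theorems \ref{th:bar} and \ref{th:multi} are the first existence results for sphalerons at nonzero mixing angle.

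The main difficulty is that a Palais--Smale sequence may spread out and vanish locally. Its energy could then end up in the massless fields, which may be nonabelian and for which there is no coercivity. Also, $Y$, $K$ and $P$ scale differently, so no Lagrange multiplier can be removed by rescaling. A similar situation, with terms of three different homogeneities and possibly zero mass, was treated for the mixed dispersion Schr\"odinger equation by d'Avenia, Pomponio and Schino \cite{DPS}. Following \cite{J,HIT}, they add a dilation variable to the functional and obtain Palais--Smale sequences that asymptotically satisfy a Poho\v zaev identity. We take this idea from them and use it with
\begin{equation}\label{J}
J(s,u)=e^{-s}Y(u)+e^sK(u)+e^{3s}P(u).
\end{equation}
In \cite{DPS} the identity gives boundedness. Here it reads $Y=K+3P+o(1)$, and it bounds the curvature energy by the Higgs energy. We then show, by a local estimate involving only the massive fields, that the Higgs energy cannot spread out.

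For Theorem \ref{th:multi} we use a second device of \cite{DPS}, which goes back to \cite{BW}: a symmetry twisted by a sign excludes the unwanted solutions, in our case the vacua. The relevance of parity for sphalerons is known in the physics literature, in particular from work of Axenides, Johansen and Nielsen. The use of a gauge-invariant metric together with Uhlenbeck's theorems follows Taubes.

Section \ref{s2} treats the general system and contains the proofs of Theorems \ref{th:gen} and \ref{th:bar}. Section \ref{s3} is devoted to Theorem \ref{th:multi}. Section \ref{s4} lists what we leave open.

\medskip

\noindent{\bf Notations.}
$B(y,R)$ is an open ball in $\RT$, $\B^d$ is the closed unit ball of $\R^d$, and $\|\cdot\|_p$ is the norm of $L^p(\RT)$. We write $E(u;\Omega)$, $Y(u;\Omega)$, and so on, for the integrals restricted to $\Omega$, and we put $Q:=-Y+K+3P$. Constants $C$ depend only on $G$, its action and scalar product, and $V$. Constants $C_R$ may also depend on $R$. Both may change from line to line.

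\section{The general case}\label{s2}

Throughout this section \eqref{V1}--\eqref{V3} hold.

\subsection{The functional framework}

A \emph{configuration} is a pair $u=(A,\Phi)\in H^1_\loc(\RT)$. A \emph{test pair} is a compactly supported $v=(a,\varphi)\in H^1(\RT)$, on which gauge transformations act by $(UaU^{-1},U\varphi)$. Applying the covariant derivative $\nabla_A$ to each component, we define
\[
\|v\|_A^2:=\|\nabla_Av\|_2^2+\|v\|_2^2 .
\]
Kato's inequality $|\nabla|v||\le|\nabla_Av|$ and the Sobolev inequality give
\begin{equation}\label{kato}
\|v\|_p\le C\|v\|_A\quad(2\le p\le6),\qquad \|v\|_{A'}\le(1+C\|A'-A\|_3)\|v\|_A .
\end{equation}
Since $\big||\Phi|-|\phi_0|\big|\le\dist(\Phi,\M)$, Kato's inequality and \eqref{V2} also give
\begin{equation}\label{mod}
\big\||\Phi|-|\phi_0|\big\|_{H^1(\Omega)}^2\le CE(u;\Omega)\qquad\text{for every open set }\Omega .
\end{equation}
The first variation is
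\[
E'(u)[v]=\int_\RT\big(\langle F,d_Aa\rangle+\langle D\Phi,D\varphi+a\Phi\rangle+\langle\nabla V(\Phi),\varphi\rangle\big)\,dx ,
\]
where $(d_Aa)_{ij}=D_ia_j-D_ja_i$. We denote by $\|E'(u)\|_*$ its supremum over the test pairs with $\|v\|_A\le1$. This quantity is invariant under gauge transformations and rigid motions. Weak solutions are the configurations with $\|E'(u)\|_*=0$.

Let $H_A$ be the completion of the test pairs with respect to $\|\cdot\|_A$. Suppose $E(u)<+\infty$. By \eqref{mod} and \eqref{V1}--\eqref{V3}, we have $\Phi\in L^\infty+L^6$ and $\nabla V(\Phi)\in L^2$. Hence, by \eqref{kato}, $Y$, $K$ and $P$ are of class $C^1$ on the affine space $u+H_A$, and in particular on $X$.

We give $X$ the Riemannian metric $\|\cdot\|_A$. Along a curve of length $L$ starting at $(0,\phi_0)$ we have $\|A\|_3\le CL$. So, by \eqref{kato}, on bounded sets this metric is uniformly equivalent to the $H^1$ metric, and $X$ is complete.

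We shall use two results of Uhlenbeck. The first is \cite[Theorem 1.3]{U}. The second is her weak compactness theorem, in the version for noncompact manifolds \cite[Theorem A$'$]{W}.

\begin{lemma}\label{le:U}
\begin{enumerate}[label=\rm(\alph*)]
\item There is $\kappa_0>0$ such that, if $B=B(y,R)$, $A\in H^1(B)$ and $R\int_B|F|^2\le\kappa_0$, then some gauge transformation in $H^2(B,G)$ turns $A$ into $A'$ with $\dv A'=0$ and $\|A'\|_{H^1(B)}\le C_R\|F\|_{L^2(B)}$.
\item If $A_j\in H^1_\loc(\RT)$ have curvatures bounded in $L^2(\RT)$, then, along a subsequence and after gauge transformations, $A_j$ is bounded in $H^1_\loc(\RT)$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{le:small}
For every $R\ge1$ there is $\e_R\in(0,1)$ such that, if $B=B(y,R)$ and $e:=E(u;B)\le\e_R$, then in a suitable gauge on $B$
\[
\|A\|_{H^1(B)}+\|\Phi-\phi_0\|_{H^1(B)}\le C_R\sqrt e .
\]
\end{lemma}

\begin{proof}
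Take the gauge of Lemma \ref{le:U} (a). By \eqref{mod}, $\|\Phi\|_{L^4(B)}\le C_R$, so $\nabla\Phi=D\Phi-A\Phi$ has norm at most $C_R\sqrt e$ in $L^2(B)$. By Poincar\'e's inequality and \eqref{V2}, the mean of $\Phi$ lies within $C_R\sqrt e$ of a point of $\M$. A constant gauge transformation moves this point to $\phi_0$.
\end{proof}

The next lemma is classical, cf.\ \cite{JT}.

\begin{lemma}\label{le:reg}
Let $u$ be a weak solution with finite energy. Then $Q(u)=0$. Moreover, there is a gauge transformation $U$ with $U(0)=\mathrm{Id}$ such that $U\cdot u$ is smooth and in radial gauge, that is, its connection satisfies $\sum_ix_iA_i=0$.
\end{lemma}

\begin{proof}
On small balls take the gauges of Lemma \ref{le:U} (a). There \eqref{YMH} has the form $\Delta u=b(u,\nabla u)$, with $b$ smooth and $|b|\le C(1+|u||\nabla u|+|u|^3)$. Thus $u\in W^{2,3/2}_\loc\subset W^{1,3}_\loc$. Then $u\in W^{2,p}_\loc$ for all $p<3$, and bootstrapping shows that $u$ is smooth.

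A transition map $h$ between two of these gauges solves $dh=hA-A'h$ with $A,A'$ smooth, so it is smooth. The bundle defined by these maps is trivial because $\RT$ is contractible, and this gives a global smooth gauge. Parallel transport along the rays from the origin, followed by a constant transformation, yields $U$.

Let $\mathsf e$ be the energy density. By \eqref{YMH} and the Bianchi identity, the tensor
\[
T_{ij}=\sum_k\langle F_{ik},F_{jk}\rangle+\langle D_i\Phi,D_j\Phi\rangle-\delta_{ij}\mathsf e\in L^1(\RT)
\]
is divergence free. Test with $\eta(x/R)x$, where $\eta$ is a cut-off function equal to $1$ near $0$, and let $R\to+\infty$. We obtain $0=\int\operatorname{tr}T=-Q(u)$.
\end{proof}

\subsection{Some compactness results}

We begin with local compactness.

\begin{proposition}\label{pr:loc}
Let $E(u_j)$ be bounded and $\|E'(u_j)\|_*\to0$. Along a subsequence, there are gauge transformations $U_j$ with $U_j(0)=\mathrm{Id}$ and a smooth solution $u$ in radial gauge such that $U_j\cdot u_j\rightharpoonup u$ in $H^1_\loc$. Moreover, the densities of $Y$, $K$ and $P$ converge in $L^1_\loc$. In particular, $E(u)\le\liminf_jE(u_j)$.
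\end{proposition}

\begin{proof}
By Lemma \ref{le:U} (b), after gauge transformations $A_j$ is bounded in $H^1_\loc$. Composing with constants, we may assume that these transformations equal $\mathrm{Id}$ at $0$. By \eqref{mod} and $\nabla\Phi_j=D\Phi_j-A_j\Phi_j$, also $\Phi_j$ is bounded in $H^1_\loc$. So, along a subsequence, $u_j\to u$ weakly in $H^1_\loc$ and strongly in $L^4_\loc$.

It follows that $F_j-dA_j$ and $D\Phi_j-d\Phi_j$ converge strongly in $L^2_\loc$, that $\nabla V(\Phi_j)\rightharpoonup\nabla V(\Phi)$ in $L^2_\loc$, and that $V(\Phi_j)\to V(\Phi)$ in $L^1_\loc$. Hence $u$ is a weak solution with finite energy.

For $0\le\eta\in C_c^\infty(\RT)$, the test pairs $v_j=\eta(u_j-u)$ have $\|v_j\|_{A_j}$ bounded and tend to $0$ in $L^4$. Therefore
\[
o(1)=E'(u_j)[v_j]=\int_\RT\eta\big(|d(A_j-A)|^2+|d(\Phi_j-\Phi)|^2\big)\,dx+o(1),
\]
so $F_j$ and $D\Phi_j$ converge strongly in $L^2_\loc$. Finally we compose with the gauge transformation of Lemma \ref{le:reg}. It is fixed, so it preserves weak convergence.
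\end{proof}

The following estimate shows that almost critical configurations have little Higgs energy in regions where the energy is thinly spread.

\begin{lemma}\label{le:mass}
There is a constant $C_0$ with the following property. Let $R\ge1$, $\e\le\e_R$ and $E(u)<+\infty$, and let $\Omega\subset\RT$ be a measurable set such that $E(u;B(y,R))\le\e$ for all $y\in\Omega$. Then
\begin{equation}\label{mass}
(K+P)(u;\Omega)\le\Big(\frac{C_0}R+C_R\sqrt\e\Big)E(u)+C_R\|E'(u)\|_*\sqrt{E(u)} .
\end{equation}
\end{lemma}

\begin{proof}
Fix $y\in\Omega$ and put $B=B(y,R)$ and $e=E(u;B)$. We claim that there is a test pair $v$ supported in $B$ such that
\begin{equation}\label{claim}
\|v\|_A^2\le C_Re,\qquad (K+P)(u;B(y,R/2))\le E'(u)[v]+\frac CRe+C_Re^{3/2}.
\end{equation}
The claim is gauge invariant, so we work in the gauge of Lemma \ref{le:small}. Set
\[
\psi=\Phi-\phi_0,\qquad \ell=d\psi+A\phi_0,\qquad S=D^2V(\phi_0),\qquad q=|dA|^2+|\ell|^2+\langle S\psi,\psi\rangle .
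\]
By Lemma \ref{le:small}, \eqref{V3} and the Sobolev embedding, the three differences $F-dA$, $D\Phi-\ell$ and $\nabla V(\Phi)-S\psi$ have norm at most $C_Re$ in $L^2(B)$. Also, $V(\Phi)-\frac12\langle S\psi,\psi\rangle$ has norm at most $C_Re^{3/2}$ in $L^1(B)$. Consequently
\begin{equation}\label{quad}
\int_Bq\le2e+C_Re^{3/2},\qquad 2(K+P)(u;B(y,R/2))\le\int_{B(y,R/2)}\big(|\ell|^2+\langle S\psi,\psi\rangle\big)+C_Re^{3/2},
\end{equation}
and, for every $v=(a,\varphi)$ supported in $B$,
\begin{equation}\label{lin}
\Big|E'(u)[v]-\int_B\big(\langle dA,da\rangle+\langle\ell,d\varphi+a\phi_0\rangle+\langle S\psi,\varphi\rangle\big)\Big|\le C_Re\|v\|_{H^1}.
\end{equation}

Let $\fm$ be the orthogonal complement in $\fg$ of $\{\xi:\xi\phi_0=0\}$, and let $A_\fm$ be the $\fm$-component of $A$. The map $\xi\mapsto\xi\phi_0$ is an isomorphism from $\fm$ onto $T:=T_{\phi_0}\M$. So we can write $\psi=\xi\phi_0+\nu$, with $\xi$ taking values in $\fm$ and $\nu$ in $T^\perp$. With $Z:=A_\fm+d\xi$ we have the orthogonal splitting $\ell=Z\phi_0+d\nu$. By \eqref{V1} and \eqref{V2}, $S$ vanishes on $T$ and is positive definite on $T^\perp$. Hence
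\begin{equation}\label{coer}
|Z|^2+|\nu|^2\le Cq .
\end{equation}

Take $\eta\in C_c^\infty(B,[0,1])$ with $\eta=1$ on $B(y,R/2)$ and $|\nabla\eta|\le4/R$, and choose
\[
a=\eta A_\fm-\xi\,d\eta,\qquad\varphi=\eta\psi .
\]
Then $\|v\|_{H^1}+\|v\|_A\le C_R\sqrt e$, and
\[
da=\eta\,dA_\fm+d\eta\wedge Z,\qquad d\varphi+a\phi_0=\eta\ell+\nu\,d\eta .
\]
The integrand in \eqref{lin} therefore equals
\[
\eta\big(|dA_\fm|^2+|\ell|^2+\langle S\psi,\psi\rangle\big)+\langle dA,d\eta\wedge Z\rangle+\langle\ell,\nu\,d\eta\rangle .
\]
By \eqref{coer}, the last two terms are bounded in absolute value by $Cq/R$. Now \eqref{claim} follows from \eqref{quad} and \eqref{lin}.

To conclude, let $\{y_i\}$ be a maximal $R/2$-separated subset of $\Omega$. The balls $B(y_i,R/2)$ cover $\Omega$, and each point lies in at most $125$ of the balls $B(y_i,R)$. So every finite sum of the corresponding test pairs satisfies $\|\sum v_i\|_A^2\le C_RE(u)$. Summing \eqref{claim} over finite sets of indices and taking the supremum gives \eqref{mass}.
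\end{proof}

\begin{corollary}\label{co:gap}
There is $\e_*>0$ such that $E(u)\ge\e_*$ for every nontrivial solution $u$.
\end{corollary}

\begin{proof}
Since $Q(u)=0$, we have $E(u)=2K(u)+4P(u)\le4(K+P)(u)$. Fix $R\ge\max\{1,8C_0\}$. If $E(u)\le\e_R$, then \eqref{mass} with $\Omega=\RT$ and $\e=E(u)$ gives $1\le\frac12+4C_R\sqrt{E(u)}$.
\end{proof}

Next we prove a decomposition result in the spirit of \cite{L}. The condition $Q(u_j)\to0$ is what controls the massless fields.

\begin{proposition}\label{pr:dec}
Assume that
\begin{equation}\label{PSP}
E(u_j)\to c>0,\qquad\|E'(u_j)\|_*\to0,\qquad Q(u_j)\to0 .
\end{equation}
Then there are $m\ge1$ and smooth nontrivial solutions $u^1,\dots,u^m$ with $c=\sum_{i=1}^mE(u^i)$.
\end{proposition}

\begin{proof}
Consider a subsequence and $m\ge0$ sequences of points $y_j^1,\dots,y_j^m$ with two properties:
\begin{itemize}
\item $|y_j^i-y_j^k|\to+\infty$ for $i\ne k$;
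\item $u_j(\cdot+y_j^i)$ converges, in the sense of Proposition \ref{pr:loc}, to a nontrivial solution $u^i$.
\end{itemize}
By Corollary \ref{co:gap}, $m\e_*\le c$. So we may choose the subsequence and the points in such a way that $m$ is maximal.

Let $r_j\to+\infty$ so slowly that the balls $B(y_j^i,r_j)$ are disjoint and
\[
(Y,K,P)\big(u_j;B(y_j^i,r_j)\big)\to(Y,K,P)(u^i),\qquad i=1,\dots,m .
\]
Let $\Omega_j$ be the complement of the union of these balls. For every $R\ge1$,
\[
\sup_{y\in\Omega_j}E(u_j;B(y,R))\to0 .
\]
Indeed, otherwise Proposition \ref{pr:loc}, applied around suitable points of $\Omega_j$, would give a further nontrivial limit, against the maximality of $m$.

Lemma \ref{le:mass} now yields $\limsup_j(K+P)(u_j;\Omega_j)\le C_0c/R$ for every $R\ge1$, that is, $(K+P)(u_j;\Omega_j)\to0$. Since $Q(u_j)\to0$ and $Q(u^i)=0$ for each $i$, we also have $Q(u_j;\Omega_j)\to0$. Therefore $Y(u_j;\Omega_j)\to0$, and $c=\sum_iE(u^i)$. As $c>0$, we have $m\ge1$.
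\end{proof}

\subsection{Proofs of Theorems \ref{th:gen} and \ref{th:bar}}

Let $\cC$ be the space of continuous maps $\RT\to\M$ that tend to $\phi_0$ at infinity, with the uniform topology. We first show that configurations of small energy have a well-defined topological type.

\begin{lemma}\label{le:retr}
There are $\e_0>0$ and a continuous map $\Theta\colon\{u\in X:E(u)\le\e_0\}\to\cC$ such that $\Theta(u)=\Phi$ whenever $K(u)=P(u)=0$.
\end{lemma}

\begin{proof}
For $u\in X$, let $w\in H^1(\RT,\R^N)$ be the minimizer of $\|D(\Phi+w)\|_2^2+\|w\|_2^2$, and put $\Psi=\Phi+w$. By \eqref{kato} and the Lax--Milgram lemma, $w$ is unique and depends continuously on $u$. Comparing with $w=0$, we get
\begin{equation}\label{w}
\|w\|_A^2\le CK(u).
\end{equation}
The Euler--Lagrange equation is $\sum_iD_iD_i\Psi=w$. It is gauge covariant, and in any gauge it reads
\[
\Delta\Psi=w-2\sum_iA_i\de_i\Psi-(\dv A)\Psi-\sum_iA_iA_i\Psi .
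\]
For $B=B(y,1)$ set $\Lambda=\|A\|_{H^1(B)}+\|\Psi-\phi_0\|_{H^1(B)}+\|w\|_{L^2(B)}$, and suppose $\Lambda\le M$. The right-hand side of the equation has norm at most $C_M\Lambda$ in $L^{3/2}(B)$. This bounds $\Psi-\phi_0$ in $W^{2,3/2}$, hence in $W^{1,3}$ and in $L^{10}$, on a smaller ball. There the right-hand side has norm at most $C_M\Lambda$ in $L^{5/3}$. Since $W^{2,5/3}\hookrightarrow C^{0,1/5}$, we conclude that
\begin{equation}\label{hold}
\|\Psi-\phi_0\|_{C^{0,1/5}(B(y,1/2))}\le C_M\Lambda .
\end{equation}

We use \eqref{hold} twice. In the original gauge, it shows that $\Psi$ is continuous and tends to $\phi_0$ at infinity. It also shows that the H\"older norm of $\Psi$ is bounded when $u$ ranges in an $H^1$-bounded set. Since $u\mapsto\Psi-\phi_0$ is continuous into $L^2$, it is then continuous into $L^\infty$.

If $E(u)$ is small, then in the gauge of Lemma \ref{le:small} we have $\Lambda\le C\sqrt{E(u)}$, by \eqref{w} and \eqref{kato}. The distance from $\M$ is gauge invariant, so \eqref{hold} gives $\dist(\Psi,\M)\le C\sqrt{E(u)}$ on $\RT$. For small $\e_0$ we can therefore define $\Theta(u)$ as the nearest point projection of $\Psi$ onto $\M$. If $K(u)=P(u)=0$, then $w=0$ and $\Phi$ takes values in $\M$, so $\Theta(u)=\Phi$.
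\end{proof}

\begin{proposition}\label{pr:mm}
Let $d\ge1$ and let $\gamma_0\in C(\de\B^d,X)$ satisfy $K\circ\gamma_0=P\circ\gamma_0=0$ and $E\circ\gamma_0<\e_0$. Assume that the Higgs component of $\gamma_0$ has no continuous extension $\B^d\to\cC$. Set
\[
\Gamma:=\{\gamma\in C(\B^d,X):\gamma|_{\de\B^d}=\gamma_0\},\qquad c:=\inf_{\gamma\in\Gamma}\max_{\B^d}E\circ\gamma .
\]
Then $\e_0\le c<+\infty$, and there is a sequence satisfying \eqref{PSP}.
\end{proposition}

\begin{proof}
Since $X$ is an affine space, $\Gamma\ne\emptyset$. If some $\gamma\in\Gamma$ satisfied $E\circ\gamma\le\e_0$, then $\Theta\circ\gamma$ would extend the Higgs component of $\gamma_0$. Hence $c\ge\e_0>\max E\circ\gamma_0$.

For $s\in\R$ and $u\in X$ let $s\star u=\big(e^{-s}A(e^{-s}\cdot),\Phi(e^{-s}\cdot)\big)$. The map $(s,u)\mapsto s\star u$ is continuous, and the functional \eqref{J} satisfies
\[
J(s,u)=E(s\star u),\qquad\de_sJ(s,u)=Q(s\star u).
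\]
Let $\widetilde\Gamma$ be the class of continuous maps $\B^d\to\R\times X$ that equal $(0,\gamma_0)$ on $\de\B^d$. If $\gamma\in\Gamma$, then $(0,\gamma)\in\widetilde\Gamma$. If $(s,\gamma)\in\widetilde\Gamma$, then $s\star\gamma\in\Gamma$. So the min--max value of $J$ over $\widetilde\Gamma$ equals $c$.

We apply the min--max principle in the following form \cite[Theorem 3.2]{G}. Suppose that a $C^1$ functional on a complete Finsler manifold has a min--max value larger than its supremum on the boundary data. Then, for any sequence of admissible sets on which its maxima tend to that value, there is a Palais--Smale sequence at that value whose distance from those sets tends to zero.

We take $\R\times X$ with the product metric and the sets $\{0\}\times\gamma_j(\B^d)$, where $\gamma_j\in\Gamma$ and $\max E\circ\gamma_j\to c$. We obtain $(s_j,z_j)$ such that
\[
s_j\to0,\qquad J(s_j,z_j)\to c,\qquad\de_sJ(s_j,z_j)\to0,\qquad\|\de_uJ(s_j,z_j)\|_*\to0 .
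\]
Dilating a configuration and a test pair by $s_j$ changes $\|v\|_A$ by a factor between $e^{-2|s_j|}$ and $e^{2|s_j|}$. Hence $u_j:=s_j\star z_j$ satisfies \eqref{PSP}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:bar}]
The map $U\mapsto U\phi_0$ is a diffeomorphism from $SU(2)$ onto $\M=\mathbb S^3$. So $U_0\phi_0$ has nonzero degree and cannot be joined to the constant $\phi_0$ in $\cC$. Both end points of the paths have zero energy. It remains to apply Proposition \ref{pr:mm} with $d=1$, and then Proposition \ref{pr:dec}.
\end{proof}

In general, boundary data of zero energy need not be available, and we use the following construction. For $\phi\in\M$ and $\zeta\in T_\phi\M$, let $\omega_\phi(\zeta)$ be the element $\xi\in\fg$ of least norm such that $\xi\phi=\zeta$. Then $\omega$ is a smooth $G$-equivariant $1$-form on $\M$. For every smooth map $f$ with values in $\M$,
\begin{equation}\label{can}
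A^f:=-f^*\omega\qquad\text{satisfies}\qquad df+A^ff=0 .
\end{equation}

\begin{proof}[Proof of Theorem \ref{th:gen}]
We first check that $\pi_k(\M)\ne0$ for some $k\ge3$. Let $H$ be the stabilizer of $\phi_0$ and let $G'=[G,G]$, a compact connected semisimple group. The manifold $\M=G/H$ fibres over the torus $G/(G'H)$ with fibre $G'\phi_0$. Hence $\pi_k(\M)=\pi_k(G'\phi_0)$ for $k\ge2$. The fibre has finite fundamental group and, by \eqref{V4}, positive dimension. Its universal cover is thus a closed simply connected manifold of positive dimension. By Serre's theorem \cite{S}, a finite simply connected complex with nonzero reduced homology mod $2$ has infinitely many nonzero homotopy groups. This proves the assertion.

Represent a nonzero element of $\pi_k(\M)$ by a smooth map $f\colon\R^{k-3}\times\RT\to\M$ that equals $\phi_0$ outside a compact set. Let $d=k-2$ and identify $\de\B^d$ with $\R^{k-3}\cup\{\infty\}$, which consists of two points if $k=3$. Put $f_t=f(t,\cdot)$ and $f_\infty=\phi_0$. Since $\cC$ is the third loop space of $\M$, the map $t\mapsto f_t$ has no continuous extension $\B^d\to\cC$. The same holds after a dilation in $x$. Define
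\[
\gamma_0(t):=s_0\star(A^{f_t},f_t).
\]
By \eqref{can}, $K$ and $P$ vanish along $\gamma_0$. Hence $E(\gamma_0(t))=e^{-s_0}Y(A^{f_t},f_t)<\e_0$ for all $t$, provided $s_0$ is large. Propositions \ref{pr:mm} and \ref{pr:dec} give a smooth nontrivial solution.

Finally, let $c_*\ge\e_*$ be the infimum of the energies of the nontrivial solutions. By Lemma \ref{le:reg}, a minimizing sequence of solutions satisfies \eqref{PSP} with $c=c_*$. So $c_*=\sum_{i=1}^mE(u^i)\ge mc_*$, whence $m=1$ and $E(u^1)=c_*$.
\end{proof}

\section{The axially symmetric case}\label{s3}

From now on we consider the model \eqref{WS}.

\subsection{The functional framework}

Let $\mu_n:=\inf_{\cS_n}E$. The sign that excludes the vacua from $\cS_n$ comes from
\begin{equation}\label{sign}
\rho_n(R_{\pi/n}\tau)=-\mathrm{Id}.
\end{equation}
It forces $\Phi(0)=0$, and hence $E(u)>0$, for every $u\in\cS_n$.

\begin{lemma}\label{le:ek}
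The set $\cS_n$ is not empty. Moreover, there are configurations $u_j$ such that $E(u_j)\to\mu_n$, $\|E'(u_j)\|_*\to0$ and $\sigma^*u_j=\rho_n(\sigma)\cdot u_j$ for all $\sigma\in\Sigma$.
\end{lemma}

\begin{proof}
Let $f\colon\RT\setminus\{0\}\to\mathbb S^3$ be the $0$-homogeneous map which, for $|x|=1$, is the normalization of $\big((x_1+\mathrm ix_2)^n,x_3\big)$. Then $f\circ\sigma=\rho_n(\sigma)f$. Since $\omega$ is equivariant, the pair $(A^f,f)$ has the required symmetry. Its curvature is homogeneous of degree $-2$, so it is square integrable on $\{|x|>1\}$. Let $\chi$ be a smooth radial function that vanishes near $0$ and equals $1$ for $|x|\ge1$. By \eqref{can}, $(\chi A^f,\chi f)\in\cS_n$.

Choose $u_j^0=(A_j^0,\Phi_j^0)\in\cS_n$ with $E(u_j^0)\le\mu_n+j^{-2}$. The group $\Sigma$ acts isometrically on $H_{A_j^0}$ by $v\mapsto\rho_n(\sigma)^{-1}\cdot\sigma^*v$. Let $H_j$ be the subspace of fixed points, and let $\Pi$ be the average over $\Sigma$, which is the orthogonal projection onto $H_j$. Averaging shows that smooth test pairs are dense in $H_j$. Hence $E\ge\mu_n$ on $u_j^0+H_j$.

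Ekeland's principle \cite{E} gives $u_j\in u_j^0+H_j$ such that $E(u_j)\le E(u_j^0)$ and
\[
\|u_j-u_j^0\|_{A_j^0}\le\frac1j,\qquad|E'(u_j)[v]|\le\frac1j\|v\|_{A_j^0}\quad\text{for all }v\in H_j .
\]
By invariance, $E'(u_j)[v]=E'(u_j)[\Pi v]$ for every test pair $v$, as in the principle of symmetric criticality \cite{P}. By \eqref{kato}, $\|v\|_{A_j^0}\le C\|v\|_{A_j}$. Therefore $\|E'(u_j)\|_*\le C/j$.
\end{proof}

\subsection{A compactness result for the symmetries}

The gauge transformations in Proposition \ref{pr:loc} need not respect the symmetries. The radial gauge restores them in the limit.

\begin{lemma}\label{le:sym}
Let $u_j$ and $u$ be as in Proposition \ref{pr:loc}. Suppose that $\sigma_j^*u_j=\kappa\cdot u_j$, where $\kappa\in G$ and $\sigma_j\to\sigma$ in $O(3)$. Then $\sigma^*u=\kappa\cdot u$.
\end{lemma}

\begin{proof}
Put $\tilde u_j=U_j\cdot u_j$ and $h_j=(U_j\circ\sigma_j)\,\kappa\,U_j^{-1}$. Then $h_j(0)=\kappa$ and $\sigma_j^*\tilde u_j=h_j\cdot\tilde u_j$, that is,
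\[
dh_j=h_j\tilde A_j-(\sigma_j^*\tilde A_j)h_j,\qquad\tilde\Phi_j\circ\sigma_j=h_j\tilde\Phi_j .
\]
So $h_j$ is bounded in $W^{1,6}_\loc$, and a subsequence converges locally uniformly to some $h$ with $h(0)=\kappa$. Since $\tilde u_j\to u$ and $\sigma_j^*\tilde u_j\to\sigma^*u$ in $L^2_\loc$, we obtain
\[
dh=hA-(\sigma^*A)h,\qquad\Phi\circ\sigma=h\Phi .
\]
In particular, $h$ is smooth. Both $A$ and $\sigma^*A$ are in radial gauge, so $x\cdot\nabla h=0$. Hence $h\equiv\kappa$.
\end{proof}

\subsection{Proof of Theorem \ref{th:multi}}

Fix $n$, and apply Proposition \ref{pr:loc} to the sequence of Lemma \ref{le:ek}. The limit $u_n$ is a smooth solution with $E(u_n)\le\mu_n$. Lemma \ref{le:sym}, used for each $\sigma\in\Sigma$ with $\sigma_j=\sigma$ and $\kappa=\rho_n(\sigma)$, shows that $u_n\in\cS_n$. Thus $E(u_n)=\mu_n$. By \eqref{sign}, $\Phi_n(0)=0$ and $u_n$ is nontrivial.

Suppose now that $E(u_n)$ is bounded along a subsequence. Since $\|E'(u_n)\|_*=0$, Proposition \ref{pr:loc} provides a smooth limit $u=(A,\Phi)$ with finite energy. By \eqref{sign}, we can apply Lemma \ref{le:sym} with $\sigma_n=R_{\pi/n}\tau\to\tau$ and $\kappa=-\mathrm{Id}$. It gives $\Phi\circ\tau=-\Phi$, so $\Phi$ vanishes on the whole plane $\{x_3=0\}$. On the other hand, $|\Phi|-1\in H^1(\RT)$ by \eqref{mod}, so its trace on that plane is square integrable. This contradiction proves that $E(u_n)\to+\infty$. \qed

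\section{Open problems and related remarks}\label{s4}

\textbf{Question 1.} Can one always take $m=1$ in Theorem \ref{th:bar}?

We have not proved this, and we have not determined the Morse index of our solutions. They are expected to be unstable. If $c_*$ is the least energy of a nontrivial solution, then $m\le c_{\rm ew}/c_*$, so the answer is positive whenever $c_{\rm ew}<2c_*$. We do not claim that $c_{\rm ew}=E(u_1)$. In fact, numerical studies at $\theta_W=0$ indicate that for large $\lambda$ there are less symmetric solutions of lower energy, see \cite{M19}.

\medskip

\textbf{Question 2.} Can \eqref{YMH} have nontrivial solutions for the abelian Higgs model with quartic potential, at some value of the coupling?

When \eqref{V4} fails, $\M$ is a torus or a point, and there are no boundary data to which Proposition \ref{pr:mm} applies. So \eqref{V4} describes exactly the range of the topological argument. Corollary \ref{co:gap} and Proposition \ref{pr:dec} remain valid without it.

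\end{document}
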